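\documentclass[reqno,twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{Conj}{Conjecture}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\F{{\mathcal F}}
\def\e{\varepsilon}
\def\conv{\operatorname{conv}}
\let\le=\leqslant
\let\ge=\geqslant

\begin{document}
\title[Lines crossing intersecting convex sets]{On lines crossing
intersecting convex sets and the conjecture of Mart\'inez-Sandoval,
Rold\'an-Pensado and Rubin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a finite family of convex sets in $\R^d$, any $k$ of which have a
common point. We prove that if $d\le 2k-1$, then some line meets a
fraction of the sets bounded below in terms of $k$ alone. This fails
for $d\ge 2k$, so the result answers a question of B\'ar\'any and Kalai
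for lines in all dimensions. We also show, by perturbing a doubly ruled
quadric, that the conjecture of Mart\'inez-Sandoval, Rold\'an-Pensado
and Rubin on flat transversals is false in every dimension $d\ge4$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper contains two results about a conjecture on flats crossing
convex sets, posed in \cite{MRR}. We begin with its statement.

\begin{Def}
Finite families $\F_1,\dots,\F_m$ of convex sets in $\R^d$ are
\emph{colorfully intersecting} if $K_1\cap\dots\cap K_m\ne\emptyset$
whenever $K_i\in\F_i$. One family is \emph{$k$-wise intersecting} if
any $k$ or fewer of its members have a common point. A collection of
flats \emph{crosses} a family if each member meets one of the flats.
\end{Def}

The model example consists of flats. Let $\F_i$ be a family of generic
flats of codimension $k_i$. These families are colorfully intersecting
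exactly when $\sum k_i\le d$, and a generic flat of dimension $k_i$
crosses $\F_i$. The conjecture says that arbitrary convex sets behave
no worse.

\begin{Conj}[{\cite[Conjecture 1]{MRR}}]\label{conj}
For every $d$ there is a number $h$ with the following property. If
$\F_1,\dots,\F_d$ are colorfully intersecting families in $\R^d$, then
there are integers $k_i\ge0$ with $k_1+\dots+k_d\le d$ such that each
$\F_i$ is crossed by at most $h$ flats of dimension $k_i$.
\end{Conj}

Let $k$ of the families coincide, and let the others be $\{\R^d\}$.
Then the conjecture predicts that a $k$-wise intersecting family in
$\R^{2k-1}$ has a line meeting a fixed fraction of its members.
B\'ar\'any and Kalai \cite[Section 8.1]{BK} ask for which $k,r,d$ a
$k$-wise intersecting family in $\R^d$ must have an $r$-flat meeting a
fixed fraction of the sets.

For $r=1$ and $d\le k$ such a line exists, by Helly's theorem applied
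to a projection. Most of the later work concerns $k=2$, $d=3$.
B\'ar\'any \cite{B} treated cylinders. B\'ar\'any, Dillon, P\'alv\"olgyi
and Varga \cite{BDPV} treated two families, each lying in parallel
planes; they also have a result in $\R^{2k-1}$ for $k$ families of
three sets. General pairwise intersecting sets in $\R^3$ are the
subject of a recent paper of Rubin \cite{R}. Our first theorem answers
the question for lines and every $k$. We claim it as new for $k\ge3$.

\begin{Thm}\label{thm:line}
For every $k$ there is $c_k>0$ such that every finite $k$-wise
intersecting family $\F$ of convex sets in $\R^d$, $d\le2k-1$, has a
line meeting at least $c_k|\F|$ of its members. For $d\ge2k$ there are
arbitrarily large $k$-wise intersecting families in $\R^d$ in which no
line meets more than $2d-2$ members.
\end{Thm}

So this prediction of the conjecture is correct. The conjecture itself
is not.

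\begin{Thm}\label{thm:example}
For every $n$ there are convex polytopes $A_1,\dots,A_n$ and
$B_1,\dots,B_n$ in $\R^4$ such that every $A_i$ meets every $B_j$, no
two-dimensional plane meets five of the $A_i$, and no line meets six of
the $B_j$.
\end{Thm}

\begin{Cor}\label{cor}
Conjecture~\ref{conj} is false for every $d\ge4$.
\end{Cor}

The idea of the example comes from the work of Khovanskii and Novikov
\cite{KN} on Arnold's conjecture about hyperbolic hypersurfaces. They
deform a piece of a doubly ruled quadric into a ruled \emph{strip},
shift its segments until no line runs across all of them, and then
thicken the strip, which creates no new lines. We do this in $\R^4$,
where both families of lines of the quadric can be destroyed together.
Convex sets near a hyperbolic paraboloid were used for other
transversal problems in \cite{CGH}.

Theorem~\ref{thm:line} is proved by a different method. Ramsey's
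theorem lets us assume that the common points of the sets have
coordinates of very different orders of magnitude. These orders are
described by a tree, and we find the line by induction on the tree.
The proof gives no explicit value of $c_k$, and it does not show that a
bounded number of lines cross the whole family.

\section{Preliminaries: Homogeneous configurations}\label{sec:prelim}
In this section and the next one $d=2k-1$, $D=2k$ and $N=2d+1$.

\begin{Def}
A \emph{configuration} on an ordered set $X$ of indices is a choice of
a point $p_t\in\R^d$ for every $k$-element subset $t\subset X$. For a
finite $S\subset X$ and $i\in X\setminus S$ put
$$K_i^S=\conv\{p_t : i\in t\subset S\cup\{i\}\}.$$
The configuration is \emph{pierced} if for some $S$ there is a line
meeting $K_i^S$ for $N$ different indices $i\notin S$.
\end{Def}

Theorem~\ref{thm:line} will be deduced from the following statement.

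\begin{Thm}\label{thm:finite}
There is $n=n(k)$ such that every configuration on $n$ indices is
pierced.
\end{Thm}

We assume that Theorem~\ref{thm:finite} is false, and reach a
contradiction in \S\ref{ssec:end}. A point $p$ is identified with the
$D$-dimensional vector $(1,p)$. The first step is the usual
Ehrenfeucht--Mostowski construction of indiscernibles.

\begin{Lem}\label{lem:field}
There are a real closed field $F$ and a configuration on $\Q$, with
points in $F^d$, such that
\begin{enumerate}
\item it is not pierced over $F$;
\item any $D$ of the vectors $p_t$ are linearly independent;
\item for every increasing bijection $\pi$ of $\Q$ there is an
automorphism of $F$ taking each $p_t$ to $p_{\pi(t)}$.
\end{enumerate}
\end{Lem}
\begin{proof}
There are arbitrarily large real configurations which are not pierced.
A limit of pierced configurations on a finite set is pierced, so we may
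take them in general position. Their subconfigurations are not pierced
either.

Enumerate all integer polynomials in the coordinates of the points
$p_t$, $t\subset\{1,\dots,m\}$, for all $m$. By Ramsey's theorem, for
each $\nu$ we can find a subconfiguration on $\nu$ indices in which
each of the first $\nu$ polynomials has the same sign under all
increasing substitutions of indices. Rename its indices, preserving the
order, by the first $\nu$ terms of a fixed enumeration of $\Q$. An
ultraproduct of these configurations is a configuration on $\Q$
satisfying (1) and (2), in which the sign of every integer polynomial
depends only on the order of the indices. Hence $\pi$ induces an
order-preserving automorphism of the field generated by the
coordinates. It extends to the real closure $F$ of this field.
\end{proof}

We call property (3) \emph{homogeneity}. For positive $a,b\in F$ write
$a\ll b$ if $Ma<b$ for all integers $M$, and $a\sim b$ if $a/b-1$ is
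infinitesimal. An element bounded in absolute value by an integer has a
\emph{standard part}, the real number defining the same cut in $\Q$.
Let $\Gamma$ be the multiplicative group of positive elements of $F$
modulo those which are neither infinitesimal nor infinite. It is an
ordered vector space over $\Q$, which we write additively.

\begin{Lem}\label{lem:gaps}
Let $x$ be a strictly increasing function from a dense partially
ordered set to an ordered abelian group. Suppose that the sign of
$(x_3-x_2)-(x_2-x_1)$ is the same for the values $x_1<x_2<x_3$ of $x$
on all chains of length three. Then on every chain of length four the
gap $x_3-x_2$ exceeds all integer multiples of $x_2-x_1$, or all
integer multiples of $x_4-x_3$.
\end{Lem}
\begin{proof}
Insert $M$ elements between the second and the third element of the
chain. If the sign is nonnegative, each of the $M+1$ new gaps is at
least $x_2-x_1$. Otherwise each is at least $x_4-x_3$.
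\end{proof}

From now on a \emph{tuple} is a set $t=\{t_1<\dots<t_k\}$ of rationals
in $(0,1)$. For finite sets of rationals, $t\prec t'$ means
$\max t<\min t'$. The next lemma is a form of P\'or's theorem on vector
sequences \cite{P}.

\begin{Lem}\label{lem:coord}
There are linear coordinates $f_1,\dots,f_D$ on $F^D$, invariant under
those $\pi$ which fix all rationals outside $(0,1)$, such that
$f_v(p_t)>0$ for all tuples $t$, and
$$\frac{f_w}{f_v}(p_t)\ll\frac{f_w}{f_v}(p_{t'})
\qquad\text{if } v<w \text{ and } t\prec t'.$$
\end{Lem}
\begin{proof}
Choose $k$-element sets $a_1\prec\dots\prec a_{D-1}$ in $(-\infty,0)$
and $b_1\prec\dots\prec b_{D-1}$ in $(1,\infty)$, and use the same
letters for the corresponding vectors. By homogeneity the determinants
of all $\prec$-chains of length $D$ have the same sign. We choose the
orientation making them positive, and put
$$f_v(q)=\det(a_1,\dots,a_{v-1},q,b_v,\dots,b_{D-1}).$$
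These forms are positive on the $p_t$. They are independent, since
$f_v(a_j)=0$ for $j<v$ and $f_v(a_v)\ne0$ for $v<D$.

It remains to treat $w=v+1$. Put
$[q,q']=\det(a_1,\dots,a_{v-1},q,q',b_{v+1},\dots,b_{D-1})$. Insert one
more set $a$ just before $a_v$ and one more set $b$ just after $b_v$.
For $a\prec q\prec b$ let $x(q)=[a,q]/[q,b]$. The Pl\"ucker relation
gives
$$x(q')-x(q)=\frac{[a,b]\,[q,q']}{[q,b]\,[q',b]},$$
so $x$ is increasing and Lemma~\ref{lem:gaps} applies to it. Let
$x_1,\dots,x_4$ be its values on the chain $a_v,t,t',b_v$. Since
$f_v(q)=[q,b_v]$ and $f_{v+1}(q)=[a_v,q]$, we get
$$\frac{f_{v+1}}{f_v}(p_{t'})\Big/\frac{f_{v+1}}{f_v}(p_t)
=\frac{x_3-x_1}{x_2-x_1}\cdot\frac{x_4-x_2}{x_4-x_3}.$$
Both factors exceed $1$, and one of them is infinite.
\end{proof}

\section{A line meets many sets}
The argument has three parts. First we show that the order of magnitude
of each ratio $f_w/f_v$ is governed by one entry of the tuple. Next we
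arrange the coordinates in a binary tree whose nodes are labelled by
the positions of these entries. Finally we move up the tree and build
positive combinations of the $p_t$ whose coordinates fall into two
groups, with fixed ratios inside each group. Such combinations lie on a
line. The dimension enters only through a count: there are $2k-1$ nodes
and $k$ labels.

\subsection{The leading position}
Let $\varphi_v(t)\in\Gamma$ be the class of $f_v(p_t)$. By a
\emph{difference} we mean a function $\delta=\sum\lambda_v\varphi_v$
with rational $\lambda_v$ and $\sum\lambda_v=0$. By
Lemma~\ref{lem:coord} the difference $\varphi_w-\varphi_v$ is not
constant for $v\ne w$.

\begin{Def}
A difference $\delta$ has \emph{type} $(m,\sigma)$, where
$1\le m\le k$ and $\sigma=\pm1$, if $\delta(t')>\delta(t)$ for all
tuples $t,t'$ with $\sigma(t'_m-t_m)>0$.
\end{Def}

Clearly a difference has at most one type. The existence of a type is a
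variant of the lexicographic Ramsey theorem, see \cite{FG}.

\begin{Lem}\label{lem:type}
Every nonconstant difference has a type.
\end{Lem}
\begin{proof}
Call $t,t'$ \emph{close} if $\max(t_j,t'_j)<\min(t_{j+1},t'_{j+1})$ for
all $j<k$. Any two tuples are joined by a sequence of tuples, each
close to the next: subdivide the segment between them in $\Q^k$.

If $t_m$ alone is increased, the increment of $\delta$ has a sign
$\sigma_m\in\{1,0,-1\}$ which depends only on $m$. Call $m$
\emph{active} if $\sigma_m\ne0$. Since $\delta$ is not constant, active
positions exist. For active $m\ne l$ consider close tuples which differ
only in these two positions and satisfy
$$\sigma_m(t'_m-t_m)>0>\sigma_l(t'_l-t_l).$$
The sign of $\delta(t')-\delta(t)$ is the same for all such pairs. It
is not zero, because moving $t'_m$ slightly changes $\delta(t')$ and
keeps the order of the indices. Say that $m$ \emph{beats} $l$ if the
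sign is positive; otherwise $l$ beats $m$. This relation is transitive.
Indeed, if $m$ beats $l$ and $l$ beats $j$, perform the two moves in
succession, returning the entry $l$ to its place. So some $m$ beats all
other active positions.

Let $t,t'$ be close and $\sigma_m(t'_m-t_m)>0$. Change the other
entries one at a time, and each time move the entry $m$ a part of the
way from $t_m$ to $t'_m$. Every step increases $\delta$. The case of
arbitrary $t,t'$ follows by subdivision.
\end{proof}

\begin{Lem}\label{lem:stable}
Let $\delta$ and $\eta$ have types $(m,\sigma)$ and $(l,\tau)$ with
$m\ne l$. It is impossible that $a\delta+b\eta$ has type $(m,\sigma)$
and $a'\delta+b'\eta$ has type $(l,\tau)$ for positive rationals
$a,b,a',b'$.
\end{Lem}
\begin{proof}
Assume that this happens. Fix all other entries of the tuple, and let
$x=\sigma t_m$ and $y=\tau t_l$ vary in small open intervals. Write
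$P<Q$ if $x(P)<x(Q)$ and $y(P)>y(Q)$. For $P<Q$ the elements
$$U(P,Q)=\delta(Q)-\delta(P),\qquad V(P,Q)=\eta(P)-\eta(Q)$$
are positive, and $aU>bV$, $a'U<b'V$. So $U<CV$ and $V<CU$ for a fixed
integer $C$.

Take a chain $P_1<P_2<P_3<P_4$. Choose $Q$ with $x(Q)>x(P_3)$ and
$y(P_2)<y(Q)<y(P_1)$. Then
$$U(P_2,P_3)<U(P_1,Q)<CV(P_1,Q)<CV(P_1,P_2)<C^2U(P_1,P_2).$$
Choose $Q'$ with $x(Q')<x(P_2)$ and $y(P_4)<y(Q')<y(P_3)$. Then
$$U(P_2,P_3)<U(Q',P_4)<CV(Q',P_4)<CV(P_3,P_4)<C^2U(P_3,P_4).$$
These two bounds contradict Lemma~\ref{lem:gaps} applied to $\delta$.
\end{proof}

\subsection{The splitting Lemma}
\begin{Lem}\label{lem:split}
Every set $T\subset\{1,\dots,D\}$ with $|T|\ge2$ has a partition into
nonempty sets $L,H$ such that, for some $m$, all the differences
$\varphi_w-\varphi_v$ with $v\in L$, $w\in H$ have type $(m,1)$.
\end{Lem}
\begin{proof}
Let $E=\{\lambda\in\R^T:\sum\lambda_v=0\}$. Its rational points
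represent differences. Those representing constants lie in a proper
subspace. Those of type $(m,\sigma)$ are closed under positive rational
combinations. So their convex hull $C_{m,\sigma}$ is a cone containing
no other rational points, and $C_{m,-1}=-C_{m,1}$. By
Lemma~\ref{lem:type} the union of these cones is dense in $E$.
Therefore some $C_{m,1}$ has a nonempty interior $O$.

No $C_{l,\tau}$ with $l\ne m$ has interior points. Otherwise take
rational interior points $\lambda$ of $C_{m,1}$ and $\mu$ of
$C_{l,\tau}$. For large $M$ the points $M\lambda+\mu$ and
$\lambda+M\mu$ would contradict Lemma~\ref{lem:stable}. Thus $O$ and
$-O$ are disjoint open convex cones with dense union. It follows that
$O$ is a half-space $\{\sum\gamma_v\lambda_v>0\}$, where the $\gamma_v$
are not all equal. Let $L$ be the set of those $v$ for which $\gamma_v$
is least.
\end{proof}

Apply the lemma to $\{1,\dots,D\}$, then to both parts, and so on, down
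to one-element sets. Fix the resulting binary tree. The sets which
occur in it are called \emph{branches}. A branch $T$ with $|T|\ge2$ has
two children $L,H$ and a \emph{label} $m$. Let $\Lambda(T)$ be the set
of the labels of all branches contained in $T$. There are $|T|-1$
labelled branches in $T$, so the \emph{excess}
$$e(T)=|T|-1-|\Lambda(T)|$$
is nonnegative. It satisfies
\begin{equation}\label{eq:excess}
e(T)=e(L)+e(H)+o,\qquad
o=|\Lambda(L)\cap\Lambda(H)|+\big|\{m\}\cap(\Lambda(L)\cup\Lambda(H))\big|.
\end{equation}

A \emph{grid} is a product $X=X_1\times\dots\times X_k$ of nonempty
finite sets $X_1\prec\dots\prec X_k$ of rationals in $(0,1)$. Each
coordinate of a branch can be made dominant on a part of a grid.

\begin{Lem}\label{lem:dominant}
Let $T$ be a branch, and let $X$ be a grid with $|X_l|\ge2^{|T|-1}$ for
$l\in\Lambda(T)$. There are positive multiples $g_v$ of the forms $f_v$
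and subgrids $X^v\subset X$, $v\in T$, such that $X^v_l=X_l$ for
$l\notin\Lambda(T)$, and
$$g_{v'}(p_t)\ll g_v(p_t)\qquad\text{for } t\in X^v,\ v'\in T\setminus\{v\}.$$
\end{Lem}
\begin{proof}
For $|T|=1$ there is nothing to check. Otherwise apply the lemma to $L$
with $X_m$ replaced by its lower half, and to $H$ with $X_m$ replaced
by its upper half. Let $v,v'\in L$, $w,w'\in H$, $t\in X^v$ and
$t'\in X^{w'}$. Since $t_m<t'_m$,
$$\frac{g_w}{g_v}(p_t)\le\frac{g_w}{g_{v'}}(p_t)\ll
\frac{g_w}{g_{v'}}(p_{t'})\le\frac{g_{w'}}{g_{v'}}(p_{t'}).$$
Let $C$ be the geometric mean of the largest value of the left side and
the least value of the right side. Dividing all $g_w$, $w\in H$, by $C$
gives the required forms.
\end{proof}

\subsection{Balanced branches}
\begin{Def}
Let $I\subset\{1,\dots,k\}$. A \emph{design with positions in $I$}
consists of a finite set $W$ of rationals in $(0,1)$ and, for each
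$i\in W$, a finite nonempty sum
$$x^i=\sum\mu_tp_t,\qquad \mu_t>0.$$
Each tuple $t$ in this sum must have $t_l=i$ for some $l\in I$, and its
other entries must lie outside the interval $[\min W,\max W]$.

The design \emph{balances} a branch $T$, partitioned into
\emph{groups}, if
\begin{enumerate}
\item for $v,v'$ in the same group the ratios $f_v(x^i)/f_{v'}(x^i)$,
$i\in W$, are equivalent to each other in the sense of $\sim$;
\item for each $i\in W$ the space $\R^T$ is spanned by the indicator
vectors of the groups together with the standard parts of the vectors
$$q_t=\big(\mu_tf_v(p_t)/f_v(x^i)\big)_{v\in T}$$
given by the terms of $x^i$.
\end{enumerate}
A branch is \emph{$s$-balanced in $I$} if it is balanced, with at most
$s$ groups, by designs with positions in $I$ and arbitrarily large $W$.
\end{Def}

Condition (2) will let us make the ratios in (1) exactly equal. Note
that $\sum q_t$ is the indicator vector of $T$. So in the case of one
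group the standard parts of the $q_t$ span $\R^T$ by themselves.

Both conditions survive if we delete elements of $W$ or multiply each
$x^i$ by its own positive factor. By homogeneity they also survive any
order-preserving displacement of the indices of the design within
$(0,1)$, the coefficients being transformed by the corresponding
automorphism of $F$.

\begin{Lem}\label{lem:base}
Let $T$ be a branch.
\begin{enumerate}
\item If $l\notin\Lambda(T)$, then $T$ is $1$-balanced in $\{l\}$.
\item If $T$ has label $m$ and $o=0$ in \eqref{eq:excess}, then $T$ is
$2$-balanced in $\{m\}$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Apply Lemma~\ref{lem:dominant} to a large grid, and put $W=X_l$.
For $i\in W$ and $v\in T$ choose $t(v)\in X^v$ whose entry $l$ is $i$.
Put $x^i=\sum_v p_{t(v)}/g_v(p_{t(v)})$. Then $g_v(x^i)\sim1$, and the
standard part of $q_{t(v)}$ is the basis vector $\mathbf e_v$ of
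$\R^T$.

(2) Apply Lemma~\ref{lem:dominant} to $L$ and to $H$ with the same
large grid, and put $W=X_m$. The sets $\Lambda(L)$, $\Lambda(H)$ and
$\{m\}$ are disjoint. So for $i\in W$, $v\in L$ and $w\in H$ there is a
tuple $t(v,w)\in X^v\cap X^w$ whose entry $m$ is $i$. Put
$$y_v=\sum_{w\in H}\frac{p_{t(v,w)}}{g_w(p_{t(v,w)})},\qquad
x^i=\sum_{v\in L}\frac{y_v}{g_v(y_v)},\qquad
s=\sum_{v\in L}\frac1{g_v(y_v)}.$$
We have $g_w(y_v)\sim1$ for $w\in H$, and $g_{v'}(y_v)\ll g_v(y_v)$ for
$v'\in L\setminus\{v\}$. Hence $g_v(x^i)\sim1$ on $L$ and
$g_w(x^i)\sim s$ on $H$. This is condition (1) for the groups $L,H$.

Let $\beta_v$ be the standard part of $1/(s\,g_v(y_v))$, so that
$\sum\beta_v=1$. The standard part of $\sum_wq_{t(v,w)}$ is
$\mathbf e_v+\beta_v\mathbf 1_H$. Thus the span in condition (2)
contains $\R^L$. Modulo $\R^L$ the standard part of $q_{t(v,w)}$ is
$\beta_v\mathbf e_w$. Taking $v$ with $\beta_v>0$ we obtain the rest of
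$\R^T$.
\end{proof}

The next lemma joins two designs. It uses the fact that one index can
occupy different positions in different tuples.

\begin{Lem}\label{lem:glue}
Let $T$ have children $L,H$ and label $m$. Let $L$ be $s$-balanced in
$I_L$ and $H$ be $s'$-balanced in $I_H$, where $\{s,s'\}=\{1,2\}$. If
$\min I_L>m$ or $\max I_H<m$, then $T$ is $2$-balanced in
$I_L\cup I_H$.
\end{Lem}
\begin{proof}
Take designs for $L$ and $H$ of the same large size, and displace them
so that they have the same set $W$. If $\min I_L>m$, all entries $t_m$
in the design for $L$ lie to the left of $W$. Move the indices of this
design which lie to the left of $W$ below all indices of the other
design. If $\max I_H<m$, move in the same way the indices of the design
for $H$ which lie to the right of $W$. In both cases we achieve
$t_m<t'_m$ for every tuple $t$ of the first design and every tuple $t'$
of the second.

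Denote by $Y$ the $1$-balanced child and by $Z$ the other one. Let
$y^i$ and $z^i$ be the vectors of their designs. A ratio of two
coordinates of a positive combination lies between the least and the
largest of the same ratios for its terms. So by Lemma~\ref{lem:split},
whichever of $L,H$ is $Y$,
\begin{equation}\label{eq:separate}
\frac{f_w}{f_v}(z^i)\ll\frac{f_w}{f_v}(y^j)
\qquad\text{for } v\in Z,\ w\in Y,\ i,j\in W.
\end{equation}

Rescale the $y^i$ and choose positive multiples $g_v$ of the $f_v$ so
that $g_w(y^i)\sim1$ for $w\in Y$, and $g_v(z^i)\sim s_G(i)$ for all
$v$ in a group $G$ of $Z$, with some $s_G(i)>0$. This is possible by
condition (1). Put
$$a(i)=\max_{w\in Y}g_w(z^i),\qquad b_G(i)=\max_{v\in G}g_v(y^i).$$
By \eqref{eq:separate} we have $a(i)/s_G(i)\ll1/b_G(j)$ for all $i,j$.
Hence there are $C_G\in F$ with
$$a(i)/s_G(i)\ll C_G\ll1/b_G(i)\qquad\text{for all } i\in W.$$
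Let $h(i)=\min_GC_Gs_G(i)$. Then $a(i)\ll h(i)$, and
$h(i)b_G(i)\ll s_G(i)$ for every $G$. Thus in the sum
$$x^i=z^i+h(i)y^i$$
the first summand is negligible in the coordinates from $Y$, and the
second one in the coordinates from $Z$.

For at least half of the indices $i\in W$ the minimum $h(i)$ is
attained at the same group $G$. Keep only these indices, and unite $Y$
with $G$. For $w\in Y$ and $v\in G$ we have
$g_w(x^i)/g_v(x^i)\sim C_G$, so condition (1) holds. In condition (2)
the terms of $h(i)y^i$ span $\R^Y$. Modulo $\R^Y$, the terms of $z^i$
and the indicator vectors span $\R^Z$, as they did before.
\end{proof}

\begin{Lem}\label{lem:induction}
If $T$ is a branch and $e(T)<|I|$, then $T$ is $2$-balanced in $I$.
\end{Lem}
\begin{proof}
We use induction on $|T|$. If $|T|=1$, apply Lemma~\ref{lem:base}(1).
Otherwise let $L,H,m$ be as above, and put
$$I_-=\{l\in I:l<m\},\qquad I_+=\{l\in I:l>m\}.$$
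By \eqref{eq:excess} and induction both children are $2$-balanced in
$I$.

If some $l\in I_-$ is not in $\Lambda(H)$, then $H$ is $1$-balanced in
$\{l\}$ and Lemma~\ref{lem:glue} applies. The same happens if some
$l\in I_+$ is not in $\Lambda(L)$. So we may assume that
$$I_-\subset\Lambda(H),\qquad I_+\subset\Lambda(L).$$
If $m\in I$ and $o=0$, apply Lemma~\ref{lem:base}(2). In all other
cases \eqref{eq:excess} gives $e(L)+e(H)<|I_+|+|I_-|$. Hence
$e(L)<|I_+|$ or $e(H)<|I_-|$. The two possibilities are symmetric, and
we take the first one. Then $L$ is $2$-balanced in $I_+$.

If $I\not\subset\Lambda(H)$, then $H$ is $1$-balanced in $I$, and
Lemma~\ref{lem:glue} applies. If $I\subset\Lambda(H)$, then
$o\ge|I_+|+|\{m\}\cap I|=|I|-|I_-|$. Therefore $e(H)<|I_-|$, and $H$ is
$2$-balanced in $I_-$. Moreover $I\not\subset\Lambda(L)$, for otherwise
$o\ge|I|$. So $L$ is $1$-balanced in $I$, and Lemma~\ref{lem:glue}
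applies again.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:line}}\label{ssec:end}
We first prove Theorem~\ref{thm:finite}. Let $T=\{1,\dots,D\}$ and
$I=\{1,\dots,k\}$. If $\Lambda(T)\ne I$, then $T$ is $1$-balanced in
$I$. Otherwise $e(T)=2k-1-k<|I|$, and Lemma~\ref{lem:induction}
applies. In either case some design with $|W|=N$ balances $T$ with at
most two groups.

By condition (1) there are positive $\gamma_v$ and $s_G(i)$ such that
$\rho_v=\gamma_vs_G(i)/f_v(x^i)\sim1$ for $v\in G$. For a fixed $i$
consider the linear system
$$\sum_t\xi_t(q_t)_v-\kappa_G\rho_v=\rho_v-1\qquad
(G\text{ a group},\ v\in G)$$
in the unknowns $\xi_t,\kappa_G$. Its matrix is bounded, and by
condition (2) the standard part of the matrix has rank $D$. The right
side is infinitesimal. By Cramer's rule there is an infinitesimal
solution. Then $\tilde x^i=\sum(1+\xi_t)\mu_tp_t$ is still a positive
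combination, and
$$f_v(\tilde x^i)=(1+\kappa_G)s_G(i)\gamma_v\qquad\text{for } v\in G.$$
So all the $\tilde x^i$ lie in one subspace of $F^D$ of dimension at
most two. Dividing each of them by the sum of its coefficients, we get
$N$ collinear points. They lie in the sets $K_i^S$, where $S$ consists
of the indices of the design which are not in $W$. This contradicts
Lemma~\ref{lem:field}(1), and Theorem~\ref{thm:finite} is proved.

To pass to a positive fraction we use the fractional Helly theorem of
Matou\v sek \cite{M}, in the following form. \emph{For every $\alpha>0$,
every $m$ and every bound on description complexity there is $\beta>0$
with this property: if at least $\alpha\binom M{m+1}$ of the
$(m+1)$-tuples among $M>m$ semialgebraic subsets of $\R^m$ of that
complexity have a common point, then $\beta M$ of the subsets have a
common point.}

Let $K_1,\dots,K_M$ be $k$-wise intersecting in $\R^{2k-1}$, and let
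$n$ be given by Theorem~\ref{thm:finite}. Repeating all sets equally
often, we may assume $M\ge2n$. Choose $p_t\in\bigcap_{i\in t}K_i$, so
that $K_i^S\subset K_i$. Every set of $n$ indices has a partition
$S\cup W$ with $|W|=N$ such that a line meets all $K_i^S$, $i\in W$. By
averaging, there is one $S$ of size $n-N$ for which this holds for a
fraction at least $1/\binom nN$ of all $N$-element sets $W$ disjoint
from $S$.

The polytope $K_i^S$ has at most $2^n$ vertices. So the pairs
$(a,b)\in\R^{2d}$, $b\ne0$, for which the line $a+\R b$ meets it form a
semialgebraic set of complexity bounded in terms of $k$. Since
$N=2d+1$, Matou\v sek's theorem gives a line meeting at least
$\beta(M-n)\ge\beta M/2$ of the sets, with $\beta$ depending only on
$k$. For $d<2k-1$, include $\R^d$ in $\R^{2k-1}$ and project the line
back.

Finally let $d\ge2k$, and identify $\R^d$ with the space of monic
polynomials of degree $d$. Let $K_i$ be the flat of polynomials
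divisible by $(X-i)^2$. Any $k$ of these flats have a common point. A
line $P+\R Q$, with $Q\ne0$ and $\deg Q<d$, can meet $K_i$ only if $i$
is a root of $P'Q-PQ'$. This polynomial is nonzero and has degree at
most $2d-2$.\qed

\section{Example}
In this section we prove Theorem~\ref{thm:example} and
Corollary~\ref{cor}. The coordinates in $\R^4$ are $(x,y,z,u)$, and we
may assume $n\ge6$.

We start from the quadric $z=xy$ lifted to the parabolic cylinder
$u=x^2$. Its lines $x=\mathrm{const}$ remain lines, while the lines of
the second family become parabolas, and belong to a two-parameter
family of plane curves. The sets $A_i$ will be close to the lines and
the sets $B_j$ to the convex hulls of these curves. At this stage every
line $x=\mathrm{const}$ meets all the curves, and the plane of every
curve meets all these lines.

We remove the transversals in two steps. First we shift the lines, as
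the segments of a strip are shifted in \cite{KN}, and the transversal
planes disappear. Then we shrink the $B_j$ so that they leave the
lines, and thicken the lines just enough to reach them.

\subsection{A strip without transversal planes}
For $\e\ge0$ and $i=1,\dots,n$ consider the lines
$$\ell_i=\{(i,\ y,\ iy+\e i^4,\ i^2):y\in\R\}.$$

\begin{Lem}\label{lem:planes}
If $\e>0$, no plane meets five of the lines $\ell_i$.
\end{Lem}
\begin{proof}
A plane is given by two independent affine equations. If a nontrivial
combination of them contains neither $y$ nor $z$, then on $\ell_i$ it
becomes a nonzero polynomial in $i$ of degree at most two. Otherwise
the equations express $y$ and $z$ as affine functions of $x$ and $u$.
Then at a point of $\ell_i$ both $y$ and $z$ are given by polynomials
in $i$ of degree at most two, and $z=iy+\e i^4$ is an equation of
degree four.
\end{proof}

\subsection{Polytopes across the strip}
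Choose points $(s_j,\tau_j)\in\R^2$, $j=1,\dots,n$, such that no
nonzero polynomial of degree at most two vanishes at six of them. Let
$p_{ij}$ be the point of $\ell_i$ with $y=s_j+\tau_ji$, and put
$P_j=\conv\{p_{1j},\dots,p_{nj}\}$. The convex combination
$\sum_h\lambda_hp_{hj}$ has coordinates
\begin{equation}\label{eq:point}
x=\sum\lambda_hh,\quad u=\sum\lambda_hh^2,\quad y=s_j+\tau_jx,\quad
z=s_jx+\tau_ju+\e\sum\lambda_hh^4.
\end{equation}
In particular $u\ge x^2$ on $P_j$, with equality only at the points
$p_{ij}$.

\begin{Lem}\label{lem:lines}
If $\e\ge0$ is small enough, every line meeting six of the $P_j$ is one
of the $\ell_i$.
\end{Lem}
\begin{proof}
First let $\e=0$. Take a line with a point $(x_0,y_0,z_0,u_0)$ and a
direction $(x_1,y_1,z_1,u_1)$. If it meets the plane $y=s+\tau x$,
$z=sx+\tau u$, then
$$(y_0-s-\tau x_0)(z_1-sx_1-\tau u_1)=(z_0-sx_0-\tau u_0)(y_1-\tau x_1).$$
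This holds at six of the points $(s_j,\tau_j)$, and hence identically.
The coefficients of $s^2$ and $s\tau$ give $x_1=u_1=0$. The coefficient
of $s$ gives $z_1=x_0y_1$, so $y_1\ne0$. The remaining coefficients
give $u_0=x_0^2$ and $z_0=x_0y_0$. Since the line meets some $P_j$, the
number $x_0$ is one of $1,\dots,n$, and the line is $\ell_{x_0}$.

Now suppose that for a sequence $\e\to0$ there are lines, different
from the $\ell_i$, which meet six of the $P_j$. Passing to a
subsequence, we may assume that the six indices $j$ are fixed and that
the lines converge. By the first part the limit is an unperturbed line
$\ell_i$. So our lines have the form
$$x=i+a(y),\qquad u=i^2+2ia(y)+b(y),\qquad z=iy+\e i^4+c(y),$$
where $a,b,c$ are affine functions. Let $\rho>0$ be the largest
absolute value of their coefficients. Then $\rho\to0$.

Consider a common point of the line and $P_j$. Its coordinate $y=y_j$
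tends to $s_j+\tau_ji$. By \eqref{eq:point},
$$a(y_j)=\sum\lambda_h(h-i),\qquad b(y_j)=\sum\lambda_h(h-i)^2.$$
Since the numbers $h-i$ are integers,
\begin{equation}\label{eq:vertex}
|a(y_j)|\le b(y_j),\qquad \Big|\sum\lambda_hh^4-i^4\Big|\le4n^3b(y_j).
\end{equation}
Also $z-xy=\tau_j(u-x^2)+\e\sum\lambda_hh^4$, and $u-x^2=b-a^2$. Hence
$$c(y_j)-y_ja(y_j)-\tau_jb(y_j)
=-\tau_ja(y_j)^2+\e\Big(\sum\lambda_hh^4-i^4\Big)=o(\rho).$$

Divide $a,b,c$ by $\rho$ and pass to a limit
$(\bar a,\bar b,\bar c)\ne0$. The polynomial
$\bar c(y)-y\bar a(y)-\tau\bar b(y)$ has degree at most two and
vanishes at the six points $(s_j+\tau_ji,\tau_j)$. These are the images
of the $(s_j,\tau_j)$ under an invertible linear map, so the polynomial
is zero. Thus $\bar b=0$ and $\bar c=y\bar a$, which forces $\bar a$ to
be constant. By \eqref{eq:vertex} this constant is zero. So
$(\bar a,\bar b,\bar c)=0$, a contradiction.
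\end{proof}

\subsection{Thickening}
Fix $\e>0$ for which Lemma~\ref{lem:lines} holds. For $0<\eta<1$ put
$$p'_{ij}=(1-\eta)p_{ij}+\frac\eta n\sum_{h=1}^np_{hj},\qquad
A_i=\conv_j\{p'_{ij}\},\qquad B_j=\conv_i\{p'_{ij}\}.$$
The sets $A_i$ and $B_j$ share the point $p'_{ij}$. We have
$B_j\subset P_j$, and $u>x^2$ on $B_j$. So $B_j$ meets none of the
lines $\ell_i$, and by Lemma~\ref{lem:lines} no line meets six of the
$B_j$.

As $\eta\to0$, each $A_i$ converges to a segment of $\ell_i$. If for
arbitrarily small $\eta$ some plane met five of the $A_i$, a limit of
such planes would contradict Lemma~\ref{lem:planes}. This proves
Theorem~\ref{thm:example}.\qed

\subsection{Proof of Corollary~\ref{cor}}
Let $d\ge4$. Take $\F_1=\{A_i\times\R^{d-4}\}$,
$\F_2=\{B_j\times\R^{d-4}\}$ and $\F_3=\F_4=\{\R^d\}$. For
$5\le m\le d$ let $\F_m$ consist of $n$ distinct hyperplanes orthogonal
to the $m$-th axis. These families are colorfully intersecting.

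Suppose that $n>5h$ and that each $\F_m$ is crossed by at most $h$
flats of dimension $k_m$. Projection to $\R^4$ does not increase the
dimension of a flat, so Theorem~\ref{thm:example} gives $k_1\ge3$ and
$k_2\ge2$. Clearly $k_m\ge1$ for $m\ge5$. Therefore
$\sum k_m\ge d+1$.\qed

\end{document}
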